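\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{maintheorem}{Main Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\rr}{\mathfrak{r}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title{Strings, bands and the tame--wild dichotomy for semilinear algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 16G60; Secondary 16G20, 16S35, 16W50.}
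\keywords{Semilinear algebra, Tame--wild dichotomy, Galois covering, Dieudonn\'e module}

\begin{abstract}
We show that a classification of modules by strings and bands, of the kind known for semilinear clannish algebras, holds for every finite-dimensional semilinear algebra over a field, unless the algebra is wild. The automorphisms are arbitrary, and the field may be replaced by a ring of truncated Witt vectors. Over an algebraically closed field we deduce a tame--wild dichotomy for semilinear algebras, and show that Galois coverings preserve tameness when the group has no element of order equal to the characteristic.
\end{abstract}

\maketitle

\section{Introduction}
Bennett-Tennenhaus and Crawley-Boevey \cite{BC} classified the finite-dimensional modules for semilinear clannish algebras. Their answer is indexed by strings and bands. A string carries a semisimple ring, and a band carries a skew Laurent polynomial ring or a free product of two semisimple rings. We prove that this pattern does not depend on the clannish conditions. For finite-dimensional semilinear algebras over a field, the only obstruction to it is wildness.

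Let $k$ be a commutative local artinian ring with maximal ideal $\m$ and residue field $K$, and let $G$ be a group acting on $k$ by automorphisms. Throughout we assume that
\begin{itemize}
\item[($*$)] no element of $G$ whose order is the characteristic of $K$ acts trivially on $K$.
\end{itemize}
This holds if $G$ acts faithfully on $K$, if $G$ is torsion-free, or if $K$ has characteristic zero. By a \emph{semilinear algebra} we mean a graded ring $R=\bigoplus_{g\in G}R_g$, with a homomorphism $k\to R_1$, such that $R$ has finite length over $k$ and $a\lambda=g(\lambda)a$ for $a\in R_g$ and $\lambda\in k$. Modules are left modules, and $\ell$ denotes length over $k$.

The basic example is a finite-dimensional quotient $K_{\boldsymbol\sigma}Q/I$ of a semilinear path algebra over a field. Here $k=K$, the group $G\subseteq\Aut(K)$ is generated by the automorphisms $\sigma_a$ attached to the arrows, and $I$ is homogeneous by the linear independence of characters. Other examples are the finite length quotients of the Dieudonn\'e ring, and ordinary graded algebras, for which the action is trivial.

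A graded $R$-module $X$ is an $R$-$k$-bimodule, with $v\lambda=g(\lambda)v$ for $v\in X_g$. In this way graded modules form a $k$-linear category, the category of modules for the Galois covering of $R$. The \emph{shift} $X(h)$ has components $X(h)_g=X_{gh}$. We call $X$ \emph{locally finite} if each $X_g$ has finite length.

Let $A=k\langle x,y\rangle$, and call an $A$-module a \emph{test module} if it is free of finite rank over $k$. We say that $R$ is \emph{wild} if there is a graded $R$-$A$-bimodule $Z$, finitely generated over $A$, such that for test modules $V,V'$
\[
Z\otimes_AV\cong Z\otimes_AV'\ \text{as graded modules}\quad\Longrightarrow\quad V/\m V\cong V'/\m V'.
\]
Here $A$ preserves degrees and extends the right action of $k$. Forgetting the grading of the modules $Z\otimes_AV$ is finite-to-one, by Lemma~\ref{l:forget}, so the problem of pairs of matrices is then present among ungraded $R$-modules too. When $k=K$, the algebra $R$ is not wild provided that its covering becomes tame over the algebraic closure; see Lemma~\ref{l:drozd}.

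For an indecomposable locally finite graded module $W$ we put
\[
G_W=\{h\in G\mid W(h)\cong W\},\qquad |W|=\sum_{gG_W\in G/G_W}\ell(W_g).
\]
We say that $W$ is \emph{periodic} if $|W|<\infty$. A periodic module is a \emph{string} if $G_W$ is finite, or equivalently if $W$ has finite length. It is a \emph{band} if $G_W$ has an infinite cyclic subgroup of finite index.

In \S\ref{s:rings} we attach two rings to a periodic module $W$. The first, $\hat R_W$, acts on $W$ from the right, and its identity component is the local ring $E_W$ of graded endomorphisms. The second is the quotient $R_W$ of $\hat R_W$ by the nilpotent ideal generated by $\rad E_W$. It is a crossed product of the division algebra $D_W=E_W/\rad E_W$ by $G_W$. A \emph{lift} of an $R_W$-module $V$ is an $\hat R_W$-module $\hat V$, free over $E_W$, with $\hat V/(\rad E_W)\hat V\cong V$.

\begin{maintheorem}
Let $R$ be a semilinear algebra which is not wild.
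\begin{itemize}
\item[(i)] Every periodic module $W$ is a string or a band. For a string, $R_W$ is semisimple artinian. For a band, $R_W$ is hereditary and noetherian, and is either a skew Laurent polynomial ring over a semisimple ring or a free product of two semisimple rings over a third.
\item[(ii)] Every $R_W$-module $V$ of finite dimension over $K$ has a lift $\hat V$, and up to isomorphism the module $M(W,V)=W\otimes_{\hat R_W}\hat V$ is independent of the lift. Its length is $|W|\dim_{D_W}V$. The indecomposable $R$-modules of finite length are exactly the $M(W,V)$ with $V$ indecomposable. Each occurs once, when $W$ is taken up to shift and isomorphism, and $V$ up to isomorphism.
\item[(iii)] For each $d$ there are, up to shift and isomorphism, only finitely many bands with $|W|\le d$.
\end{itemize}
\end{maintheorem}

Thus, whatever the automorphisms, all that remains to be classified is the strings, and this is a linear problem. When $k=K$ is algebraically closed, Drozd's theorem \cite{Dro} applies to the strings, and we obtain the following results in \S\ref{s:applications}.
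\begin{itemize}
\item[(a)] Every semilinear algebra is tame or wild, and not both (Theorem~\ref{t:dichotomy}).
\item[(b)] An ordinary algebra, graded by a group with no element of order equal to the characteristic, is tame if and only if its covering is tame (Corollary~\ref{c:covering}).
\item[(c)] A semilinear algebra defined over the fixed field is tame if and only if its untwisted form is tame (Corollary~\ref{c:twist}).
\item[(d)] An algebra twisted by powers of Frobenius has finitely many modules of each dimension if and only if the finite pieces of its covering have finite representation type (Corollary~\ref{c:frobenius}).
\end{itemize}

Once an automorphism has infinite order, $R$ need not be an artin algebra. Neither Drozd's theorem and its refinement \cite{CB88}, nor the extensions to perfect fields such as \cite{BPS}, then apply. The results that we know in this situation concern particular families of algebras \cite{Kra,BC,MY}.

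For trivial actions there is a long history. Covering theory, as developed by Gabriel \cite{Gab}, was extended to algebras of infinite type by Dowbor and Skowro\'nski \cite{DS85,DS87}. They introduced the description of non-gradable modules by periodic modules and their stabilizers, under additional hypotheses on the covering. For a torsion-free group acting trivially on an algebraically closed field, Dowbor \cite{Dow} proved that tameness forces these stabilizers to be cyclic, and statement (b) is the subject of a preprint of Drozd and Ovsienko \cite{DO}, which uses boxes. We do not use these results. Some restriction on torsion is necessary in (b), as Geiss and de la Pe\~na \cite{GP} showed.

The proof has the outline of the functorial filtration argument in \cite{Rin,BC}, and we borrow from \cite{BC} the use of top and bottom subfunctors of $\Hom_R(W,-)$ and of a splitting lemma. Since no words are available, their role is taken by three constructions of wild families, each obtained by cutting off parts of infinite modules. The first shows that a periodic module can only extend in two directions. The second, which is the key step, shows that a non-split homomorphism out of a band is a sum of two homomorphisms, each vanishing at one end. It exploits the wildness of pairs of flags over a non-semisimple ring, a phenomenon observed for local rings in \cite{OPV}. The third bounds the number of bands.

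There are two respects in which \cite{BC} is more general. It allows any division ring of coefficients, whereas we can only treat division rings which are finite over their centres, by taking $k$ to be the centre. It also allows infinite-dimensional algebras, for which our theorem fails in general; see \S\ref{s:necessity}. Note also that we do not list the strings, which may occur in continuous families.

\section{Preliminaries}
\subsection{Graded modules}
Homomorphisms between graded modules preserve degree, and are denoted by $\Hom$ without a subscript. Unlabelled tensor products are over $k$. For an ungraded module $M$, let $\tilde M$ be the graded module with a copy of $M$ in every degree, where $a\in R_h$ maps the copy in degree $g$ to the copy in degree $hg$. Then $\tilde M(h)=\tilde M$ for all $h$, and for graded $X$ we have
\[
\Hom_R(X,M)=\Hom(X,\tilde M).
\]

Say that distinct elements $g,h\in G$ are \emph{adjacent} if $R_{hg^{-1}}$ or $R_{gh^{-1}}$ is non-zero. This makes $G$ into a graph of bounded valency, on which $G$ acts by right multiplication. The support of an indecomposable graded module spans a connected subgraph.

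For $U\subseteq G$, a \emph{local homomorphism} $X\to X'$ on $U$ is a family of additive maps $f_g:X_g\to X'_g$ ($g\in U$) such that $f_h(av)=af_g(v)$ for $g,h\in U$, $a\in R_{hg^{-1}}$ and $v\in X_g$. If $U$ is finite and $X,X'$ are locally finite, these form a $k$-module of finite length.

\begin{lemma}\label{l:decomp}
Let $X$ and $W$ be locally finite graded modules, with $W$ indecomposable.
\begin{itemize}
\item[(i)] The module $X$ is a direct sum of indecomposables. The ring $\End(W)$ is local, and its non-units act nilpotently on each $W_g$.
\item[(ii)] The maps $W\to X$ which are not split monomorphisms form a subgroup $\rad(W,X)$. The dimension of $\Hom(W,X)/\rad(W,X)$ over $\End(W)/\rad\End(W)$ is the number of summands isomorphic to $W$ in any decomposition of $X$ into indecomposables.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The existence of a decomposition is standard; see \cite[\S2]{DS87}, or \cite[\S3.5]{CB94}, which applies since the subgroups of finite definition are $k$-submodules of modules of finite length. The rest follows by applying Fitting's lemma in each degree.

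(ii) Fix $g$ with $W_g\neq0$. Only finitely many summands of $X$ are non-zero in degree $g$. A finite sum of non-units is nilpotent on $W_g$, so a map $W\to X$ splits if and only if one of its components is an isomorphism.
\end{proof}

\begin{lemma}\label{l:forget}
If $X$ is a graded module of finite length, then $\tilde X\cong\bigoplus_{h\in G}X(h)$. Consequently an $R$-module of finite length underlies only finitely many non-isomorphic graded modules with support in a given finite set.
\end{lemma}

\begin{proof}
The first statement is seen degree by degree. If $X$ and $X'$ have the same underlying module, it shows that each indecomposable summand of $X'$ is a shift of a summand of $X$. Only finitely many such shifts are supported in the given set.
\end{proof}

\subsection{Parameterizing rings}\label{s:rings}
Let $W$ be periodic. For $h\in G_W$, consider the endomorphisms of the $R$-module $W$, written on the right, which send $W_g$ into $W_{gh}$ for all $g$. These form the component of degree $h$ of a $G_W$-graded ring $\hat R_W$. Each component contains a unit $u_h$, and $u_h\lambda=h(\lambda)u_h$ for $\lambda\in k$. We write $E=E_W$ for the identity component, $\n=\rad E$ and $D=D_W=E/\n$. We define $R_W=\hat R_W/\n\hat R_W$.

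The ring $E$ acts on each non-zero $W_g$ through a local artin algebra, and $\ell(W_g)\le|W|$. Hence $\n^{|W|}=0$, and $D$ is a finite-dimensional division algebra over $K$.

\begin{lemma}\label{l:rings}
If $W$ is a string or a band, then $R_W$ has the form stated in part \emph{(i)} of the Main Theorem. Every finite-dimensional $R_W$-module $V$ has a lift which has projective dimension at most one, and is projective if $W$ is a string.
\end{lemma}

\begin{proof}
For a finite subgroup $H$ of $G_W$, let $S_H$ be the part of $R_W$ with degrees in $H$. By ($*$), the subgroup of $H$ acting trivially on $K$ has invertible order. Since the trace of a Galois extension is surjective, there is $c\in K$ with $\sum_{h\in H}h(c)=1$. If $\pi$ is a $D$-linear projection of an $S_H$-module onto a submodule, then $\sum_{h\in H}u_hc\,\pi\,u_h^{-1}$ is an $S_H$-linear one. So $S_H$ is semisimple, which deals with strings.

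If $W$ is a band, then $G_W$ has a finite normal subgroup $H$ such that either $G_W/H\cong\Z$, or $G_W=H'*_HH''$ with $H$ of index two in $H'$ and $H''$; see \cite[Theorem 5.12]{SW}. Accordingly $R_W$ is a skew Laurent polynomial ring over $S_H$, or is the free product of $S_{H'}$ and $S_{H''}$ over $S_H$. It is hereditary by \cite[Theorem 7.5.3]{MR} or \cite[Corollary 2.5]{Ber}. It is noetherian because it is finitely generated on each side over a skew Laurent polynomial ring over $D$.

Take a resolution $0\to P_1\to P_0\to V\to0$ by finitely generated projective $R_W$-modules, with $P_1=0$ for a string. As $\n\hat R_W$ is nilpotent, it lifts to a map $\hat P_1\to\hat P_0$ of projective $\hat R_W$-modules. These modules are projective over $E$, and the map is a split monomorphism of $D$-modules modulo $\n$. It is therefore a split monomorphism of $E$-modules, and its cokernel is the required lift.
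\end{proof}

If $G$ acts faithfully on $K$, then every ideal of $R_W$ is homogeneous, so $R_W$ is a simple ring. If the map $\hat R_W\to R_W$ is split by a graded ring homomorphism, then $\hat R_W\otimes_{R_W}V$ is a lift of $V$, and $M(W,V)=W\otimes_{R_W}V$, as in \cite{BC}. This is so, for example, when $k=K$ is algebraically closed and $G_W$ is trivial or infinite cyclic.

\begin{lemma}\label{l:supports}
For each $d$, there are only finitely many possibilities for the support and the group $G_W$ of a periodic module with $W_1\ne0$ and $|W|\le d$.
\end{lemma}

\begin{proof}
The support is a connected graph containing $1$, on which $G_W$ acts freely with at most $d$ orbits. So each orbit has a point within distance $d$ of $1$, and $G_W$ is generated by elements within distance $2d+1$ of $1$. Balls in $G$ are finite.
\end{proof}

\subsection{A criterion for wildness}
For an $A$-module $V$, let $Y=V\oplus V$, and let $V_1,\dots,V_5\subseteq Y$ be the images of the maps sending $v$ to
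\[
(v,0),\quad(0,v),\quad(v,v),\quad(v,xv),\quad(v,yv).
\]
For a test module, each $V_i$ is a free direct summand of the free $k$-module $Y$. We write $Y'$ and $V_i'$ for the modules obtained from a second test module $V'$.

Below we construct several functors $V\mapsto X(V)$ with values in graded modules. In each case $X(V)$ is the cokernel of a natural map $X_1\otimes V\to X_0\otimes V$, for fixed graded modules $X_0,X_1$ with $X_0$ locally finite, and its support lies in a fixed finite set. Thus $X(V)=Z\otimes_AV$, where $Z=X(A)$ is finitely generated over $A$.

\begin{lemma}\label{l:criterion}
Let $X$ be such a functor, and let $N$ be a non-zero finite-dimensional $K$-vector space. Suppose that, for test modules, each homomorphism $X(V)\to X(V')$ induces a linear map $N\otimes Y\to N\otimes Y'$, compatibly with identities and composition, and that this map sends $N\otimes V_i$ into $N\otimes V_i'$ for all $i$. Then $R$ is wild.
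\end{lemma}

\begin{proof}
A linear map preserving the five subspaces is the same as an $A$-homomorphism $N\otimes V\to N\otimes V'$. So $X(V)\cong X(V')$ implies $(V/\m V)^n\cong(V'/\m V')^n$, where $n=\dim N$. Now use the Krull--Schmidt theorem.
\end{proof}

\subsection{Modules on a strip}\label{s:strip}
Let $\gamma\in G$ have infinite order. A \emph{strip} is a finite union $\Pi$ of cosets $g\langle\gamma\rangle$. Choosing coset representatives gives a function $\hgt:\Pi\to\Z$, with finite fibres, such that $\hgt(g\gamma)=\hgt(g)+1$. The heights of adjacent elements differ by at most some constant $c\ge1$. Replacing $\gamma$ by $\gamma^c$ and $\hgt$ by $\lfloor\hgt/c\rfloor$, we can and do assume that they differ by at most one.

By a \emph{module on the strip} we mean a locally finite graded module $L$, supported in $\Pi$, with $L(\gamma)\cong L$. We write $L^n$ for the sum of its components of height $n$. The conditions defining a homomorphism between such modules only involve two consecutive heights at a time.

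\begin{lemma}\label{l:extend}
Let $L,L'$ be modules on a strip, and let $\rho>\ell(L^0)\,\ell(L'^0)$. If $f:L\to L'$ is a local homomorphism defined at the heights in $[n-\rho,n+\rho]$, then some homomorphism $L\to L'$ agrees with $f$ at the heights $n-1$, $n$ and $n+1$.
\end{lemma}

\begin{proof}
Let $H_n^i$ be the $k$-module of local homomorphisms at height $n$ which extend to the heights in $[n,n+i]$. Then $H_n^{i+1}$ consists of the elements of $H_n^0$ which are compatible with an element of $H_{n+1}^i$. By periodicity, the length of $H_n^i$ is independent of $n$. So if $H_n^i=H_n^{i+1}$ for one $n$, this holds for all $n$, and the descending chains are constant from $i$ onwards. This happens for some $i\le\rho-1$, since $\ell(H_n^0)<\rho$.

Thus each element of $H_n^{\rho-1}$ is compatible with an element of $H_{n+1}^{\rho-1}$, and can be continued indefinitely to the right. Apply this to the restriction of $f$ to height $n+1$, and argue in the same way on the left.
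\end{proof}

\section{Proof of the main theorem}
\subsection{Stabilizers}
\begin{lemma}\label{l:stabilizer}
If $R$ is not wild, then every periodic module is a string or a band.
\end{lemma}

\begin{proof}
Let $W$ be periodic, with support $\Pi$. In this proof distances, balls and spheres refer to the connected graph $\Pi$. We compose endomorphisms as functions, and write $D$ for the residue division algebra of $\End(W)$.

For $g\in\Pi$, restrict the local endomorphisms of $W$ on the ball of radius $r$ about $g$ to the ball of radius one. As $r$ increases, the images form a descending chain in a module of finite length. By the Mittag-Leffler argument, the stable image consists of restrictions of global endomorphisms. Since $G_W$ has finitely many orbits on $\Pi$, there is a radius $\rho\ge1$ at which stability is reached for every $g$.

Thus a local endomorphism $f$, defined on the ball of radius $\rho$ about $g$, agrees with a global endomorphism on the ball of radius one. The class $c_g(f)\in D$ of this endomorphism is determined by $f_g$, since an endomorphism vanishing on $W_g$ is not a unit. We call $c_g(f)$ the \emph{coefficient} of $f$ at $g$. It is multiplicative, and $c_g(f)=c_h(f)$ whenever $g,h$ are adjacent and both sides are defined. For free $k$-modules $P,P'$ of finite rank, a local homomorphism $W\otimes P\to W\otimes P'$ is a matrix of local endomorphisms, so it has coefficients in $D\otimes\Hom_k(P,P')$.

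Fix $g_0\in\Pi$, and suppose that the spheres about $g_0$ have unbounded size. Then for some $n\ge\rho+2$ the sphere of radius $n$ contains points $g_1,\dots,g_5$ whose mutual distances exceed $2\rho+2$. Let $U$ be the ball of radius $n+\rho+2$ about $g_0$, and define
\[
X(V)=(W\otimes Y)\Big/\Big(\sum_{g\notin U}RW_g\otimes Y+\sum_{i=1}^5RW_{g_i}\otimes V_i\Big).
\]
The submodule $RW_g$ is supported within distance one of $g$. So $X(V)$ agrees with $W\otimes Y$ on the ball of radius $\rho$ about $g_0$, and a homomorphism $f:X(V)\to X(V')$ has a coefficient $c_{g_0}(f):D\otimes Y\to D\otimes Y'$.

Choose a shortest path from $g_0$ to $g_i$. A point on this path within distance $\rho+1$ of $g_j$ has distance at least $n-\rho-1$ from $g_0$, so it is within distance $\rho+1$ of $g_i$. This is impossible for $j\neq i$. Hence on the $\rho$-neighbourhood of the path there is a local homomorphism
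\[
W\otimes V_i\longrightarrow X(V)\xrightarrow{\ f\ }X(V')\longrightarrow W\otimes Y'/V_i'.
\]
It vanishes in degree $g_i$, so its coefficient at $g_i$ is zero. The coefficient is constant along the path, so it is also zero at $g_0$. This says that $c_{g_0}(f)$ sends $D\otimes V_i$ into $D\otimes V_i'$. By Lemma~\ref{l:criterion}, $R$ is wild.

The spheres therefore have bounded size, and $\Pi$ has at most linear growth. The group $G_W$ acts freely on $\Pi$ with finitely many orbits, so it is finitely generated and has at most linear growth. Such a group is finite or has an infinite cyclic subgroup of finite index \cite{WD}.
\end{proof}

\subsection{Homomorphisms along a strip}
Let $L$ be a module on a strip. Let $I^+$ and $I^-$ be the ideals of $\End(L)$ consisting of the endomorphisms which vanish on $L^n$ for $n\ll0$ and for $n\gg0$, respectively. We define
\[
C(L)=\End(L)/(I^++I^-).
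\]
If an endomorphism vanishes on some $L^n$, then its parts above and below height $n$ are endomorphisms, so it lies in $I^++I^-$. Thus the class of an endomorphism in $C(L)$ is determined by its restriction to any one $L^n$. In particular $C(L)$ is an artin $k$-algebra.

\begin{lemma}\label{l:key}
If $R$ is not wild, then $C(L)$ is semisimple.
\end{lemma}

\begin{proof}
Write $C=C(L)$, and choose $\rho$ as in Lemma~\ref{l:extend}, with $L'=L$. A local endomorphism $f$ defined at the heights in $[n-\rho,n+\rho]$ then has a coefficient $c_n(f)\in C$, the class of any endomorphism agreeing with $f$ at height $n$. It is multiplicative, and $c_n(f)=c_{n+1}(f)$ when both sides are defined. As before, we extend the notion to matrices.

Suppose that $\rr=\rad C$ is non-zero, and choose $r\in\End(L)$ whose class lies in $\rr$ but not in $\rr^2$. For a test module $V$, form the external direct sum
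\[
P=V_1\oplus\dots\oplus V_5\oplus Y.
\]
Let $\theta\in\End_k(P)$ be zero on $Y$, and be the inclusion $\iota_i:V_i\to Y$ on the summand $V_i$. Then $\theta^2=0$, so $u=1+r\otimes\theta$ is an automorphism of $L\otimes P$. Define two flags in $P$ by
\[
P_i^+=V_1\oplus\dots\oplus V_i,\qquad P_i^-=V_{6-i}\oplus\dots\oplus V_5\qquad(1\le i\le5),\qquad P_6^\pm=P.
\]
With $m=\rho+2$, we cut off the members of one flag on the right, and those of the other, moved by $u$, on the left:
\[
X(V)=(L\otimes P)\Big/\sum_{i=1}^6\Big(RL^{\ge im}\otimes P_i^++u\big(RL^{\le-im}\otimes P_i^-\big)\Big).
\]
This has finite length, and agrees with $L\otimes P$ at the heights in $[-\rho,\rho]$. So a homomorphism $f:X(V)\to X(V')$ has a coefficient $\phi=c_0(f)\in C\otimes\Hom_k(P,P')$.

For $i\le5$, there is a local homomorphism
\[
L\otimes P_i^+\longrightarrow X(V)\xrightarrow{\ f\ }X(V')\longrightarrow L\otimes P'/P_i'^+
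\]
defined at the heights in $[-\rho,im+\rho]$. It vanishes at height $im$, so its coefficient at height $0$ vanishes too. Hence $\phi$ preserves the flags $C\otimes P_i^+$. Similarly, the local homomorphism
\[
L\otimes P_i^-\xrightarrow{\ u\ }X(V)\xrightarrow{\ f\ }X(V')\xrightarrow{\ u'^{-1}\ }L\otimes P'/P_i'^-
\]
is defined at the heights in $[-im-\rho,\rho]$ and vanishes at height $-im$. Hence $\psi=u'^{-1}\phi u$ preserves the flags $C\otimes P_i^-$. Note that
\begin{equation}\label{e:psi}
\psi\equiv\phi+\phi\,(r\otimes\theta)-(r\otimes\theta')\,\phi\pmod{\rr^2}.
\end{equation}

Since $P_5^+=P_5^-$, both $\phi$ and $\psi$ have zero components from each $V_i$ to $Y'$. Modulo $\rr$ they are equal, and preserve two opposite flags, so their components from $V_i$ to $V_j'$ vanish modulo $\rr$ for $i\ne j$. Write $\phi_i$ and $\phi_Y$ for the diagonal components of $\phi$ modulo $\rr$. Taking the component of \eqref{e:psi} from $V_i$ to $Y'$, we obtain
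\[
\phi_Y\,(r\otimes\iota_i)=(r\otimes\iota_i')\,\phi_i\qquad\text{in }(\rr/\rr^2)\otimes\Hom_k(V_i,Y').
\]
Let $N$ be the image of $rC$ in $\rr/\rr^2$. It is a non-zero $K$-vector space. The last equation shows that left multiplication by $\phi_Y$ sends $N\otimes V_i$ into $N\otimes V_i'$. Since $Y=V_1\oplus V_2$, it sends $N\otimes Y$ into $N\otimes Y'$. The assignment $f\mapsto\phi_Y$ respects composition, because $\phi$ is block triangular. By Lemma~\ref{l:criterion}, $R$ is wild.
\end{proof}

\subsection{Top and bottom functors}
For a periodic module $W$ and an $R$-module $M$ of finite length, we define
\[
T_W(M)=\Hom_R(W,M)=\Hom(W,\tilde M),\qquad B_W(M)=\rad(W,\tilde M),\qquad F_W=T_W/B_W.
\]
The right action on $W$ makes $T_W(M)$ a left $\hat R_W$-module. A unit of degree $h$ acts by shifting a map and composing with an isomorphism $W\to W(h)$, so $B_W(M)$ is a submodule. It contains $\n T_W(M)$, so $F_W(M)$ is an $R_W$-module. Let $\Omega$ be a set of representatives of the periodic modules up to shift and isomorphism.

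\begin{lemma}\label{l:functors}
Let $M,M'$ be $R$-modules of finite length.
\begin{itemize}
\item[(i)] We have $\ell(M)=\sum_{W\in\Omega}|W|\dim_{D_W}F_W(M)$.
\item[(ii)] A homomorphism $f:M\to M'$ is invertible if $F_W(f)$ is invertible for all $W\in\Omega$.
\item[(iii)] Let $W\in\Omega$, let $\hat V$ be a lift of a finite-dimensional $R_W$-module $V$, and let $M=W\otimes_{\hat R_W}\hat V$. Then the natural map $\hat V\to T_W(M)$ induces an isomorphism $V\to F_W(M)$, and $F_{W'}(M)=0$ for all other $W'\in\Omega$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Decompose $\tilde M$ into indecomposables. As $\tilde M(h)=\tilde M$, all shifts of a summand $W$ occur with the same multiplicity. The distinct shifts are indexed by $G/G_W$, and the lengths of their components of degree $1$ add up to $|W|$. Since $\tilde M_1=M$, only periodic modules occur, and the formula follows from Lemma~\ref{l:decomp}(ii).

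(ii) The induced map $\tilde M\to\tilde M'$ is bijective on $\Hom(W,-)/\rad(W,-)$ for every indecomposable $W$. So it restricts to a split monomorphism on any finite sum of indecomposable summands of $\tilde M$. Thus $f$ is injective, and by (i) it is bijective.

(iii) As a right $\hat R_W$-module, $W$ is the direct sum of the modules $W_g\otimes_E\hat R_W$, for $g$ in any set of representatives of $G/G_W$. Hence $M=\bigoplus_gW_g\otimes_E\hat V$. It follows, degree by degree, that the natural map
\[
\bigoplus_{hG_W\in G/G_W}(W\otimes_E\hat V)(h)\longrightarrow\tilde M
\]
is an isomorphism. Since $\hat V$ is free over $E$, the assertion follows from Lemma~\ref{l:decomp}(ii).
\end{proof}

\subsection{Splitting}
The geometric series in the next proof is the one used for asymmetric bands in \cite{BC}. The remaining bands are dealt with by induction from a cyclic subgroup.

\begin{lemma}\label{l:splitting}
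Suppose that $R$ is not wild. Let $W$ be a band, let $M$ be an $R$-module of finite length, and let $\hat V$ be a lift of a finite-dimensional $R_W$-module, of projective dimension at most one. Then $\Ext^1_{\hat R_W}(\hat V,B_W(M))=0$.
\end{lemma}

\begin{proof}
Let $M'$ be the submodule of $\tilde M$ generated by the components whose degrees lie in the support of $W$ or are adjacent to it. Every homomorphism $W\to\tilde M$ has image in $M'$, and every homomorphism $M'\to W$ extends to $\tilde M$, by taking it to be zero outside the support of $W$. So $B_W(M)=\rad(W,M')$.

Choose $\gamma\in G_W$ of infinite order. Then $\langle\gamma\rangle$ has finite index in $G_W$, and after replacing $\gamma$ by a power, $L=W\oplus M'$ is a module on a strip. Let $B^+$ and $B^-$ consist of the maps in $T_W(M)$ which vanish on $W^n$ for $n\ll0$ and for $n\gg0$, respectively. Such maps are not injective, so they lie in $B_W(M)$. Conversely, an element of $\rad(W,M')$ lies in the Jacobson radical of $\End(L)$, so it has zero image in $C(L)$ by Lemma~\ref{l:key}. Therefore
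\begin{equation}\label{e:bottom}
B_W(M)=B^++B^-.
\end{equation}

Let $u\in\hat R_W$ be a unit of degree $\gamma$, and let $S$ be the subring generated by $E$ and $u^{\pm1}$. Then $W^nu=W^{n+1}$, and $B^\pm$ are $S$-modules. We claim that $\Ext^1_S(\hat V,B^\pm)=0$.

An extension of $\hat V$ by $B^\pm$ has an $E$-linear section $s$, and $\phi=usu^{-1}-s$ is an $E$-linear map $\hat V\to B^\pm$. Put
\[
\psi=-\sum_{j\ge1}u^{-j}\phi u^j\quad\text{for }B^+,\qquad\qquad\psi=\sum_{j\ge0}u^j\phi u^{-j}\quad\text{for }B^-.
\]
Consider $B^+$. As $\hat V$ is finitely generated over $E$, there is $n_0$ such that all values of $\phi$ vanish at heights below $n_0$. The values of $u^{-j}\phi u^j$ then vanish at heights below $n_0+j$. So the sum is finite at each height, and $\psi$ takes values in $B^+$. The case of $B^-$ is similar. In both cases $\psi-u\psi u^{-1}=\phi$, so $s+\psi$ is an $S$-linear section. This proves the claim.

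Since $\langle\gamma\rangle$ has finite index in $G_W$, induction and coinduction from $S$ to the crossed product $\hat R_W$ agree. Hence
\[
\Ext^1_{\hat R_W}\big(\hat V,\hat R_W\otimes_S(B^+\oplus B^-)\big)\cong\Ext^1_S(\hat V,B^+\oplus B^-)=0.
\]
By \eqref{e:bottom}, $B_W(M)$ is a quotient of this induced module. The result follows, because $\Ext^1_{\hat R_W}(\hat V,-)$ is right exact.
\end{proof}

\subsection{Finiteness of the number of bands}
Graded modules are the $k$-linear functors on the category with object set $G$ in which the morphisms $g\to h$ are the elements of $R_{hg^{-1}}$. For a finite set $U\subseteq G$, the full subcategory on $U$ defines an artin algebra $R_U$. Restriction $X\mapsto X|_U$ has fully faithful left and right adjoints $j_!$ and $j_*$.

For an $R_U$-module $N$ of finite length, $j_!N$ and $j_*N$ are supported within distance one of $U$, and have length at most a constant times $\ell(N)$. The module $j_!N$ has no non-zero quotient vanishing on $U$, and $j_*N$ has no such submodule. The canonical map $j_!N\to j_*N$ is invertible on $U$. We denote its image by $j_{!*}N$.

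\begin{lemma}\label{l:windows}
Suppose that $R$ is not wild. For given $U$ and $d$, there are only finitely many non-isomorphic indecomposable $R_U$-modules $N$ of length at most $d$ for which $j_!N\to j_*N$ is not invertible.
\end{lemma}

\begin{proof}
Suppose that the map has a non-zero kernel for infinitely many $N$. The kernel has a simple graded quotient $S$, which vanishes on $U$. As $\Hom(j_!N,S)=0$, we have $\Ext^1(j_{!*}N,S)\neq0$. There are only finitely many possibilities for $S$. So we may fix $S$, and an infinite set $\mathcal X$ of modules $X=j_{!*}N$ with $\Ext^1(X,S)\ne0$. These modules are indecomposable, pairwise non-isomorphic and of bounded length.

Let $\mathcal E_t(X)$ be the set of classes in $\Ext^1(X,S)$ obtained by pulling back along a composite of $t$ non-isomorphisms between members of $\mathcal X$. By the Harada--Sai lemma \cite[VI.1.3]{ARS}, there is a largest $t\ge0$ such that $\mathcal E_t(X)\neq\{0\}$ for infinitely many $X$. Choose distinct $X_1,\dots,X_5\in\mathcal X$ with $\mathcal E_{t+1}(X_i)=\{0\}$ and with non-zero classes $\eta_i\in\mathcal E_t(X_i)$. Then the pull-back of $\eta_j$ along any map $X_i\to X_j$ with $i\neq j$ is zero.

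Let $\iota_i:V_i\to Y$ be the inclusions, and define $X(V)$ as the extension
\[
0\to S\otimes Y\to X(V)\to\bigoplus_{i=1}^5X_i\otimes V_i\to0
\]
with class $\sum_i\eta_i\otimes\iota_i$, constructed by pushout from fixed projective presentations of the $X_i$. The submodule $S\otimes Y$ is the largest one vanishing on $U$. So a homomorphism $X(V)\to X(V')$ induces a map $\beta\in\End(S)\otimes\Hom_k(Y,Y')$ of the submodules, and a map of the quotients.

Compare the two extension classes, restrict to $X_i\otimes V_i$, and compose with the projection $\pi_i':Y'\to Y'/V_i'$. The terms involving $\eta_j\otimes\iota_j'$ with $j\neq i$ vanish by the choice of the $\eta_j$, and $\pi_i'\iota_i'=0$. Hence $(\pi_i'\beta\iota_i)\,\eta_i=0$. Since $\End(S)$ is a division algebra and $\eta_i\neq0$, it follows that $\pi_i'\beta\iota_i=0$. Thus $\beta$ preserves the five subspaces, and $R$ is wild by Lemma~\ref{l:criterion}.

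If instead the map has a non-zero cokernel for infinitely many $N$, the argument is dual. One obtains classes $\eta_i\in\Ext^1(S,X_i)$, and uses the extension of $S\otimes Y$ by $\bigoplus_iX_i\otimes Y/V_i$ with class $\sum_i\eta_i\otimes\pi_i$.
\end{proof}

\begin{lemma}\label{l:finite}
If $R$ is not wild, then for each $d$ there are only finitely many bands with $|W|\le d$, up to shift and isomorphism.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:supports}, it suffices to consider bands with a fixed support and a fixed group $G_W$. These are modules on one strip, and there is a number $\rho$ which works in Lemma~\ref{l:extend} for every pair of them. Let $U$ be the set of degrees with height in $[-\rho,\rho]$.

If $W|_U\cong W'|_U$, then Lemma~\ref{l:extend} gives homomorphisms $W\to W'$ and $W'\to W$ which are mutually inverse at height $0$. Their composites are units by Lemma~\ref{l:decomp}(i), so $W\cong W'$. It remains to see that there are only finitely many possibilities for $W|_U$.

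This module has bounded length. If $N$ is an indecomposable summand of it, then the canonical map $j_!N\to j_*N$ factors through $W$. That map cannot be invertible, since $W$ is indecomposable and has infinite length. By Lemma~\ref{l:windows}, there are only finitely many such $N$.
\end{proof}

\subsection{Completion of the proof}
Part (i) of the Main Theorem follows from Lemmas~\ref{l:stabilizer} and~\ref{l:rings}, and part (iii) is Lemma~\ref{l:finite}.

For part (ii), let $M$ be an $R$-module of finite length. By Lemma~\ref{l:functors}(i), the modules $V_W=F_W(M)$ for $W\in\Omega$ are finite-dimensional, and almost all of them are zero. Choose lifts $\hat V_W$ as in Lemma~\ref{l:rings}. The projection $\hat V_W\to F_W(M)$ lifts to an $\hat R_W$-homomorphism $\hat V_W\to T_W(M)$. For a string this is because $\hat V_W$ is projective, and for a band it is by Lemma~\ref{l:splitting}. By adjunction we obtain a homomorphism
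\[
\bigoplus_{W\in\Omega}W\otimes_{\hat R_W}\hat V_W\longrightarrow M.
\]
By Lemma~\ref{l:functors}(iii), every $F_W$ sends it to an isomorphism. By Lemma~\ref{l:functors}(ii), it is an isomorphism.

Thus $M$ is determined up to isomorphism by the modules $F_W(M)$. By Lemma~\ref{l:functors}(iii), every family of finite-dimensional $R_W$-modules with almost all terms zero arises in this way, and $M(W,V)$ is independent of the lift. The functors $F_W$ are additive, so $M$ is indecomposable if and only if exactly one $F_W(M)$ is non-zero and that one is indecomposable. The length of $M(W,V)$ is given by Lemma~\ref{l:functors}(i). This completes the proof.

\section{Applications and examples}\label{s:applications}
When $k=K$ and $U\subseteq G$ is finite, the graded modules supported in $U$ are the modules for a finite-dimensional $K$-algebra $\Lambda_U$, a quotient of $R_U$. We call these algebras the \emph{finite pieces} of the covering.

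We use three facts about a finite-dimensional algebra over an algebraically closed field. It is either tame or wild \cite{Dro}. If it is tame, then its modules of dimension $e$ depend on at most $e$ parameters \cite{P1}. It is tame provided that, for each $e$, its indecomposables of dimension $e$ are direct summands of the members of finitely many one-parameter families \cite{P2}.

\subsection{The tame--wild dichotomy}
\begin{lemma}\label{l:drozd}
Let $k=K$, with algebraic closure $\bar K$. If $\bar K\otimes\Lambda_U$ is tame for every finite $U$, then $R$ is not wild. The converse holds if $K=\bar K$.
\end{lemma}

\begin{proof}
Suppose that $R$ is wild, with bimodule $Z$ supported in $U$ and generated by $c$ elements over $A$. Let $V$ and $V'$ be simple $\bar K\langle x,y\rangle$-modules of dimension $n$, with $Z\otimes_AV\cong Z\otimes_AV'$ over $\bar K\otimes\Lambda_U$. The two modules and this isomorphism are defined over a finite extension of $K$. Their forms over that extension are test modules, so are isomorphic over $A$. Hence $V$ and $V'$ have the same annihilator in $A$, and it has finite codimension. For given $V$ this leaves only finitely many $V'$.

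Simple modules of dimension $n$ depend on $n^2+1$ parameters, and $Z\otimes_AV$ has dimension at most $cn$. Taking $n$ large shows that $\bar K\otimes\Lambda_U$ is not tame. Conversely, if $K=\bar K$ and some $\Lambda_U$ is not tame, then Drozd's theorem supplies a bimodule $Z$.
\end{proof}

\begin{definition}
Let $k=K$ be algebraically closed. We call $R$ \emph{tame} if for each $d$ there are finitely many bands $W_i$, and finitely many graded $R$-$K[t]$-bimodules $Z_j$ which are free of finite rank over $K[t]$, such that every indecomposable $R$-module of dimension at most $d$ either has the form $M(W_i,V)$ or is a direct summand of some $Z_j\otimes_{K[t]}K[t]/(t-\lambda)$.
\end{definition}

\begin{theorem}\label{t:dichotomy}
A semilinear algebra over an algebraically closed field is either tame or wild, and not both. It is tame if and only if all finite pieces of its covering are tame.
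\end{theorem}

\begin{proof}
Suppose that $R$ is not wild, so that every $\Lambda_U$ is tame. By the Main Theorem, an indecomposable of dimension at most $d$ has the form $M(W,V)$ with $|W|\le d$, and only finitely many bands occur. If $W$ is a string, then $M(W,V)$ is a direct summand of $W$, since $\hat V$ can be taken to be a summand of $\hat R_W$. By Lemma~\ref{l:supports}, after shifting, the strings with $|W|\le d$ are $\Lambda_U$-modules of bounded dimension for one finite set $U$. So they lie in finitely many one-parameter families, and $R$ is tame.

Now suppose that $R$ is tame. Let $X$ be an indecomposable $\Lambda_U$-module of dimension at most $d$, and let $M$ be an indecomposable summand of the underlying $R$-module. By Lemma~\ref{l:forget}, $\tilde M$ is a direct sum of shifts of $X$. By Lemma~\ref{l:functors}(iii), $M$ does not come from a band, so it is a summand of a member of some family $Z_j$. Using Lemma~\ref{l:forget} again, $X$ is a graded summand of a member of a shifted family $Z_j(h)$. Only finitely many of these families have support meeting $U$. Hence $\Lambda_U$ is tame, and $R$ is not wild by Lemma~\ref{l:drozd}.
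\end{proof}

\subsection{Galois coverings}
\begin{corollary}\label{c:covering}
Let $\Lambda$ be a finite-dimensional algebra over an algebraically closed field $K$, graded by a group with no element of order equal to the characteristic of $K$. Then $\Lambda$ is tame, in the usual sense, if and only if all finite pieces of its covering are tame.
\end{corollary}

\begin{proof}
We regard $\Lambda$ as a semilinear algebra with trivial action. If some $\Lambda_U$ is wild, then Lemma~\ref{l:forget} and the count of parameters in Lemma~\ref{l:drozd} show that $\Lambda$ is not tame.

If all $\Lambda_U$ are tame, Theorem~\ref{t:dichotomy} applies, and it remains to consider the modules $M(W,V)$ for a fixed band $W$. In the notation of the proof of Lemma~\ref{l:rings}, $G_W$ has an infinite cyclic subgroup of index $|H|$ or $|H'|$. This index is invertible in $K$. Let $u\in\hat R_W$ be a unit whose degree generates the subgroup, and let $S=K[u,u^{-1}]$.

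By averaging, an indecomposable $R_W$-module $V$ is a summand of $R_W\otimes_SV$, and hence of $R_W\otimes_SJ$ for a Jordan block $J$ of size at most $\dim V$. The latter module has the lift $\hat R_W\otimes_SJ$. So $M(W,V)$ is a summand of $W\otimes_SJ$. As $W$ is free of finite rank over $S$, these modules form a one-parameter family for each size of $J$.
\end{proof}

\subsection{Twists of tame algebras}
Let $K$ be any field, and attach automorphisms $\sigma_a$ of $K$ to the arrows of a finite quiver $Q$. Let $G$ be the group they generate, and let $K_0$ be its fixed field. Let $\Lambda=K_0Q/I$ be a finite-dimensional algebra such that $I$ is generated by relations in each of which all paths carry the same automorphism. The same relations define a semilinear algebra $R=K_{\boldsymbol\sigma}Q/\langle I\rangle$.

\begin{corollary}\label{c:twist}
If $\bar K\otimes_{K_0}\Lambda$ is tame, then $R$ is not wild, so its modules are classified by the Main Theorem. If $K$ is algebraically closed, then $R$ is tame if and only if $K\otimes_{K_0}\Lambda$ is tame.
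\end{corollary}

\begin{proof}
The arrows act linearly on a graded $R$-module with respect to its right $K$-structure. So the coverings of $R$ and of $K\otimes_{K_0}\Lambda$ have the same finite pieces. The first paragraph of the proof of Corollary~\ref{c:covering} needs no hypothesis on the group, and together with Lemma~\ref{l:drozd} it gives the first statement.

By the Artin--Schreier theorem, an algebraically closed field of positive characteristic has no non-trivial automorphism of finite order. So Corollary~\ref{c:covering} applies to $G$, and with Theorem~\ref{t:dichotomy} it gives the second statement.
\end{proof}

For example, the semidihedral algebra with generators $a,b$ and relations $a^3=0$, $b^2=0$ and $a^2=(ba)^nb$ is tame \cite{CB89}. For any automorphism $\sigma$ of $K$, the choice $\sigma_a=\sigma^{n+1}$ and $\sigma_b=\sigma^{2-n}$ makes the relations homogeneous. The Main Theorem therefore applies to the resulting semilinear semidihedral algebra, although the relation $a^2=(ba)^nb$ is not of clannish type.

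\subsection{Frobenius twists and Dieudonn\'e modules}
Let $K$ be algebraically closed of characteristic $p>0$. Let $G$ be infinite cyclic, with a generator acting on $K$ as a non-zero power of the Frobenius automorphism. Here $k$ need not be a field; for instance it may be a ring of truncated Witt vectors.

\begin{corollary}\label{c:frobenius}
The following are equivalent.
\begin{itemize}
\item[(i)] There are only finitely many non-isomorphic $R$-modules of each length.
\item[(ii)] There are only finitely many non-isomorphic graded modules of each length with support in any given finite set.
\end{itemize}
When they hold, the indecomposable $R$-modules of finite length are the strings, together with exactly one module for each band, both taken up to shift. If $k=K$, the conditions hold if and only if every $\Lambda_U$ has finite representation type.
\end{corollary}

\begin{proof}
That (i) implies (ii) is Lemma~\ref{l:forget}. If (ii) holds then $R$ is not wild, since $A$ has infinitely many one-dimensional modules over $K$. By Lemma~\ref{l:supports}, there are finitely many strings of each length up to shift, and each has $R_W=K$.

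For a band, $R_W=K[t,t^{-1};\sigma]$ with $\sigma$ a non-zero power of Frobenius. By Lang's theorem, every finite-dimensional module for this ring has a basis fixed by $t$, so there is exactly one indecomposable. Now (i) and the description of the indecomposables follow from the Main Theorem. The last statement is the second Brauer--Thrall theorem \cite{Bau,Bon}, applied to the algebras $\Lambda_U$.
\end{proof}

For the algebra with generators $\mathsf F,\mathsf V$ of degrees $1,-1$ and relations $\mathsf{FV}=\mathsf{VF}=\mathsf F^n=\mathsf V^n=0$, the algebras $\Lambda_U$ are string algebras of finite representation type. One recovers the finiteness in Kraft's classification \cite{Kra} of Dieudonn\'e modules killed by $p$. The corollary says that this is the only mechanism by which such finiteness can occur.

\subsection{Necessity of the hypotheses}\label{s:necessity}
If $R=KG$ is a group algebra with its natural grading, then the graded modules are equivalent to vector spaces. So $R$ is not wild in our sense, and up to isomorphism $R$ itself is the only indecomposable graded module.

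Taking $G=(\Z/p)^3$ in characteristic $p$ gives a finite-dimensional algebra which is wild in the usual sense. So condition ($*$) cannot be omitted from the Main Theorem, nor the restriction on torsion from Corollary~\ref{c:covering}. Taking $G=\Z^2$ gives a periodic module which is neither a string nor a band. So the assumption that $R$ has finite length cannot be omitted either.

\end{document}
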